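\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\Zb{\breve{\mathbb{Z}}_p}
\def\Sg{\mathfrak{S}}
\def\Mf{\mathfrak{M}}
\def\Mb{\mathbb{M}}
\def\Bb{\mathbb{B}}
\def\Lb{\mathbb{L}}
\def\Ac{\mathcal{A}}
\def\Bc{\mathcal{B}}
\def\Dc{\mathcal{D}}
\def\E{\mathcal{E}}
\def\Gc{\mathcal{G}}
\def\Ic{\mathcal{I}}
\def\Kc{\mathcal{K}}
\def\Lc{\mathcal{L}}
\def\Ol{\mathcal{O}}
\def\Pc{\mathcal{P}}
\def\T{\mathcal{T}}
\def\V{\mathcal{V}}
\def\Wc{\mathcal{W}}
\def\gf{\mathfrak{g}}
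\def\kf{\mathfrak{k}}
\def\pf{\mathfrak{p}}
\def\uf{\mathfrak{u}}
\def\JW{{}^JW}
\def\dR{\mathrm{dR}}
\def\et{\mathrm{et}}
\def\pris{\mathrm{prism}}
\def\gr{\mathrm{gr}}
\def\pr{\mathrm{pr}}
\def\Hom{\mathrm{Hom}}
\def\Ext{\mathrm{Ext}}
\def\Sym{\mathrm{Sym}}
\def\Verm{\mathrm{Verm}}
\def\ind{\mathrm{ind}}
\def\Spec{\mathrm{Spec}}
\def\lan{\langle}
\def\ran{\rangle}
\def\ra{\rightarrow}
\def\lra{\longrightarrow}
\def\ov{\overline}
\def\wt{\widetilde}
\def\Wedge{{\textstyle\bigwedge}}

\begin{document}

\title{Integral BGG decompositions and Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the integral \'etale, de Rham and coherent cohomology of proper Shimura varieties of abelian type with hyperspecial level at $p$. If the weight $\lambda$ satisfies $\lan\lambda+\rho,\alpha^\vee\ran\leq p-2$ for all roots $\alpha$, the three are isomorphic, torsion included, and the Hodge-de Rham spectral sequence degenerates modulo every power of $p$. No bound on the dimension or on the total size of $\lambda$ is needed. We deduce this from a description of the Breuil-Kisin cohomology, with its Nygaard filtration, in terms of the dual BGG complex.
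\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The cohomology of a Shimura variety with coefficients in an algebraic representation has three forms: \'etale, de Rham and coherent. Over the complex numbers they agree, by the dual BGG decomposition of Faltings \cite{Fal83}. In this paper we prove that for small weights they also agree integrally at a prime of good reduction. The smallness condition is imposed root by root, and the dimension of the variety does not enter into it.\\

Let $p$ be an odd prime, $k=\ov{\F}_p$, and $\Zb$ the ring of Witt vectors of $k$. Let $C$ be a completed algebraic closure of $\Zb[1/p]$. Let $X$ be the base change to $\Zb$ of the integral canonical model \cite{Kis} of a Shimura variety of abelian type with hyperspecial level at $p$. We assume that $X$ is proper, of relative dimension $n$, and we put $X_m=X\otimes\Z/p^m$. A dominant weight $\lambda$ gives a $\Zb$-local system $\Lb_\lambda^\vee$ on the generic fiber and a filtered flat bundle $\V_\lambda^\vee$ on $X$. Set
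\[q(\lambda)=\max_{\alpha}\,\lan\lambda+\rho,\alpha^\vee\ran,\]
where $\alpha$ runs over the roots. One calls $\lambda$ $p$-small if $q(\lambda)\leq p$. For such weights, Polo-Tilouine \cite{PT} and Lan-Polo \cite{LP} constructed an integral dual BGG complex. Its terms are automorphic vector bundles $\Wc^\vee_{w\cdot\lambda}$, indexed by a subset $\JW$ of the Weyl group. The term indexed by $w$ lies in cohomological degree $\ell(w)$ and in Hodge degree $a(w)=-\lan w\cdot\lambda,\mu\ran$, where $\mu$ is the Hodge cocharacter.\\

To pass from this complex to cohomology, earlier works impose much stronger conditions. Mokrane-Tilouine \cite{MT} and Lan-Suh \cite{LS1,LS2} use the methods of Deligne-Illusie and Fontaine-Laffaille, for Siegel and PEL type varieties. These need bounds such as $n+|\lambda|<p$ for the degeneration of the Hodge-de Rham spectral sequence, and $i+|\lambda|\leq p-2$ for the comparison with \'etale cohomology in degree $i$, cf. \cite{Fal89}. Here $|\lambda|$ is roughly the sum of all coordinates of $\lambda$. Shen (\cite{Shen} Theorem 1.2) describes the $F$-gauge structure on $H^i_\dR(X_k,\V_\lambda^\vee)$ by the dual BGG complex, for proper $X$ of PEL type and $p$-small $\lambda$ defined over $\F_p$, under the conditions $2n<p$ and $|\lambda|<p$. Bounds of this kind are necessary for general varieties: degeneration can fail in dimension $p+1$ \cite{Pet}, and crystalline cohomology can have more torsion than \'etale cohomology \cite{BMS}.

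The question we study is whether, for Shimura varieties, a bound on $q(\lambda)$ alone is enough, and whether it is enough integrally rather than only modulo $p$. Our first main result answers this question in the range $q(\lambda)\leq p-2$.

\begin{theorem}[Theorems \ref{thm comparison} and \ref{thm Shimura}]\label{thm A}
Assume that $q(\lambda)\leq p-2$, and let $i\geq 0$.
\begin{enumerate}
\item There are isomorphisms of $\Zb$-modules
\[H^i_\et(X_C,\Lb_\lambda^\vee)\simeq H^i_\dR(X,\V_\lambda^\vee)\simeq\bigoplus_{w\in\JW}H^{i-\ell(w)}(X,\Wc^\vee_{w\cdot\lambda}).\]
The same holds with coefficients modulo $p^m$, for every $m$.
\item The Hodge-de Rham spectral sequence of $\V_\lambda^\vee$ degenerates at $E_1$ on $X$ and on every $X_m$. The Hodge filtration of $H^i_\dR(X,\V_\lambda^\vee)$ consists of direct summands.
\item The spaces $H^i_\et(X_C,\Lb_\lambda^\vee/p)$ and $H^i_\dR(X_k,\V_\lambda^\vee)$ have the same semisimplification as modules over the Hecke algebra away from $p$.
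\end{enumerate}
\end{theorem}

The isomorphisms in (1) are not canonical. For $\lambda=0$ the hypothesis says that $p$ is larger than the Coxeter number. For unitary groups in $N$ variables it reads $p>N$, whatever the signatures and the degree of the CM field, although $n$ is then unbounded. The case $m=1$ of (2) is the input needed in \cite{Shen} to construct the $F$-zip on cohomology. Ortiz \cite{Ort2} conjectures that the same Hecke eigensystems occur in mod $p$ \'etale and de Rham cohomology for all restricted weights, and proves cases of this in rank two under genericity assumptions. Part (3) proves it for proper $X$ and our weights, with no assumption on the eigensystem.\\

Theorem \ref{thm A} comes from a statement on $F$-gauges in mixed characteristic. Let $\Sg=\Zb[[u]]$, with Frobenius $\varphi(u)=u^p$, and put $t=p-u$. By Imai-Kato-Youcis \cite{IKY}, the local system $\Lb_\lambda^\vee$ comes from a prismatic $F$-crystal. Let $\Mf$ be its cohomology relative to $\Sg$. There is a Frobenius isomorphism $\phi:\varphi^\ast\Mf'[1/t]\simeq\Mf[1/t]$, where $\Mf'$ is the same complex for a Galois conjugate of $\lambda$. Our second main result describes this structure by the dual BGG complex.

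\begin{theorem}[Theorems \ref{thm torsion} and \ref{thm comparison}]\label{thm B}
Assume that $q(\lambda)\leq p-2$. Then
\[H^i(\Mf)\simeq\bigoplus_{w\in\JW}H^{i-\ell(w)}(X,\Wc^\vee_{w\cdot\lambda})\otimes_{\Zb}\Sg.\]
For every $m$, the module $H=H^i(\Mf/p^m)$ has no $u$-torsion, and the Nygaard filtration $N^r=\phi(\varphi^\ast H^i(\Mf'/p^m))\cap t^rH$ satisfies
\[N^r/(N^{r+1}+tN^{r-1})\simeq\bigoplus_{a(w)=r}H^{i-\ell(w)}(X_m,\Wc^\vee_{w\cdot\lambda}).\]
\end{theorem}

Let us explain the proof. The main point is the absence of $u$-torsion. In degrees which are small compared with $p$, one proves this by playing two facts against each other: $\varphi^\ast$ multiplies lengths by $p$, while $\varphi^\ast\Mf'$ is close to $\Mf$. See Min \cite{Min} and Li-Liu \cite{LL}. In our situation the two complexes are far apart. We place them instead in a family of complexes $\Mf_g$, indexed by certain functions $g:\JW\ra\Z$, with
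\[\Mf_0=\varphi^\ast\Mf'/p^m,\qquad\Mf_{-a}=\Mf/p^m.\]
Roughly, $\Mf_g$ is obtained from $\Mf_0$ by multiplying the BGG term indexed by $w$ by $t^{g(w)}$. Between $0$ and $-a$, such a family is provided by the Nygaard filtration. We show that for Shimura varieties it continues beyond $-a$, as far as $-\frac{p}{q}a$, where $q=q(\lambda)$. The obstructions are extensions between Verma modules, and they vanish by the linkage principle for the Levi subgroup. Now the length $\tau(g)$ of the $u$-torsion of $H^i(\Mf_g)$ is a nonnegative concave function of $g$. Hence $\tau(-a)\geq(1-\frac qp)\tau(0)$. When $\Mf'=\Mf$ we also have $\tau(0)=p\tau(-a)$, and so $\tau(-a)=0$ if $p-q\geq2$.

Several tools are borrowed. The passage from Verma modules to automorphic vector bundles goes back to Faltings \cite{Fal83}; see \cite{LP,Ort1} for integral versions. The equivariant complexes we use are those of Bernstein-Lunts \cite{BL}, here for a parahoric group scheme. The comparison with \v{C}ech-Alexander complexes uses an argument of Bhatt-de Jong \cite{BdJ}, and the notion of concavity is that of discrete convex analysis \cite{Mur}.

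We do not treat non-proper Shimura varieties, and the $p$-small weights with $q(\lambda)\in\{p-1,p\}$ are not covered by the two theorems; see Remark \ref{rmk limits}.\\

The paper is organized as follows. In section 2, we prove an estimate on linked weights, recall prismatic $F$-crystals with $G$-structure, and study a de Rham complex on free $\delta$-rings. In section 3, we construct the complexes $\Mf_g$ and show that their cohomology has no $u$-torsion. In section 4, we deduce the comparison theorem and apply it to Shimura varieties.

\section{Preliminaries}

We keep the notations $k,\Zb,C,\Sg$ and $t$ of the introduction. We write $\mathbb{W}(R)$ for the Witt vectors of a ring $R$, and $\sigma$ for the Frobenius of $\Zb$, which $\varphi$ extends. For an object of a derived category, the quotient by an element of $\Sg$ is the derived one.

\subsection{Groups and weights}\label{subsection groups}
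Let $G$ be a reductive group scheme over $\Z_p$ with connected fibers, and fix a Borel pair over $\Z_p$. Subgroups, Lie algebras and representations are taken over $\Zb$. Let $\Phi$ be the set of roots, $W$ the Weyl group, $\rho$ the half sum of the positive roots, and $w\cdot\nu=w(\nu+\rho)-\rho$.

Let $\mu$ be a dominant minuscule cocharacter, $L$ its centralizer, and $P=LU_+$ the parabolic subgroup with nonnegative weights. Then $\gf=\uf_-\oplus\pf$, where $\uf_-$ has weight $-1$ under $\mu$. The groups $U_\pm$ are vector groups. Let $n$ be the rank of $\uf_-$, let $\Phi_L$ and $W_L$ be the roots and the Weyl group of $L$, and let $\JW$ be the set of minimal length representatives for $W_L\backslash W$.

We fix an integer $q$ with $1\leq q<p$, and a dominant weight $\lambda$ such that
\begin{equation}\label{eq small}
\lan\lambda+\rho,\alpha^\vee\ran\leq q\quad\text{for all }\alpha\in\Phi.
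\end{equation}
Let $V_\lambda$ and $W_\nu$ denote Weyl modules for $G$ and $L$. We put
\[V=V_\lambda^\vee,\qquad a(w)=-\lan w\cdot\lambda,\mu\ran,\qquad E_w=W_{w\cdot\lambda}^\vee\otimes\Wedge^n\uf_-,\qquad\ov E_w=E_w/p.\]
The representation $V'=(\sigma^{-1})^\ast V$ is again the dual of a Weyl module whose highest weight satisfies \eqref{eq small}. Iterating $V\mapsto V'$, we come back to $V$ after finitely many steps.

The integral form of Kostant's theorem (\cite{PT} Theorem 2.1) says that $H_i(\uf_-,V_\lambda)$ is the direct sum of the $L$-modules $W_{w\cdot\lambda}$ for $w\in\JW$ of length $i$. These are free over $\Zb$, so duality gives
\begin{equation}\label{eq Kostant}
H^i(\uf_-,V)\simeq\bigoplus_{\ell(w)=i}W_{w\cdot\lambda}^\vee,\qquad H_{n-i}(\uf_-,V/p^m)\simeq\bigoplus_{\ell(w)=i}E_w/p^m.
\end{equation}

\subsection{An estimate on linked weights}
The following lemma is where the bound $q$ is used. By a sum of roots we mean a possibly empty sum, with repetitions allowed.

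\begin{lemma}\label{lemma estimate}
Let $x,y\in W(\lambda+\rho)$ and $\delta\in\Z\Phi$. If $\beta=x-y+p\delta$ is a sum of roots of $U_+$, then
\[\lan y-x,\mu\ran\leq q\lan\delta,\mu\ran.\]
\end{lemma}
\begin{proof}
We first show that $y$ lies in the convex hull $\Pi$ of $W(x+q\delta)$. Among the points of $\Pi$ in the orbit $(W\ltimes q\Z\Phi)x$, choose a point $z$ of least norm, for a $W$-invariant euclidean norm. If $\lan z,\alpha^\vee\ran>q$ for a root $\alpha$, then $s_\alpha z+q\alpha$ lies strictly between $z$ and $s_\alpha z$, which contradicts the choice of $z$. So the dominant conjugate of $z$ lies in the closed fundamental alcove of $W\ltimes q\Z\Phi$. This alcove is a fundamental domain and contains $\lambda+\rho$. Hence $z\in W(\lambda+\rho)$, and $y\in\Pi$.

Since $|\lan x,\alpha^\vee\ran|\leq q$, the integers $\lan\delta,\alpha^\vee\ran$ and $\lan x+q\delta,\alpha^\vee\ran$ never have strictly opposite signs. Thus $\delta$ and $x+q\delta$ lie in a common closed Weyl chamber. Let $\mu'$ be the conjugate of $\mu$ which is dominant for this chamber. Then $\lan\delta,\mu'\ran\geq\lan\delta,\mu\ran$, and $\lan x+q\delta-y,\mu'\ran\geq0$ because $y\in\Pi$. Every root of $U_+$ pairs to $1$ with $\mu$ and to at most $1$ with $\mu'$. Therefore
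\[\lan\beta,\mu\ran\geq\lan\beta,\mu'\ran=(p-q)\lan\delta,\mu'\ran+\lan x+q\delta-y,\mu'\ran\geq(p-q)\lan\delta,\mu\ran.\]
This is the required inequality.
\end{proof}

For a $P$-module $E$, let $\Verm(E)=U(\gf)\otimes_{U(\pf)}E$. We view $L$-modules as $P$-modules. We say that a finite dimensional $L_k$-module $Y$ has \emph{level $j$} if all its weights are of the form $-p\delta$ with $\delta\in\Z\Phi$ and $\lan\delta,\mu\ran=j$.

\begin{proposition}\label{prop linkage}
Let $w,w'\in\JW$, let $Y$ have level $j$, and suppose that
\[\Ext^\ast_{P_k}(\ov E_w\otimes Y,\Verm(\ov E_{w'}))\neq0.\]
Then $a(w)-a(w')\leq qj$. If moreover $j=0$ and $a(w)=a(w')$, then $w=w'$.
\end{proposition}
\begin{proof}
The Verma module has an exhaustive filtration by $P$-submodules, with graded pieces $\Sym^i(\uf_-)\otimes\ov E_{w'}$. The weights of $H^\ast(U_+,k)$ are sums of roots of $U_-$. By the Hochschild-Serre spectral sequence, there is therefore a finite dimensional $L_k$-module $Y'$, whose weights are sums of roots of $U_-$, such that
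\[0\neq\Ext^\ast_{L_k}(\ov E_w\otimes Y,\ov E_{w'}\otimes Y')=\Ext^\ast_{L_k}(W_{w'\cdot\lambda}\otimes Y'^\vee,W_{w\cdot\lambda}\otimes Y^\vee).\]
Call two weights linked if they are conjugate under the dot action of $W_L\ltimes p\Z\Phi_L$. There are no extensions, in any degree, between simple $L_k$-modules whose highest weights are not linked. Moreover, the highest weight of a composition factor of $W_\nu\otimes M$ is linked to $\nu+\eta$ for some weight $\eta$ of $M$. See \cite{Jan} II.6.17, II.7.3 and II.7.5. It follows that
\[w'(\lambda+\rho)+\beta=vw(\lambda+\rho)+p\delta,\]
where $\beta$ is a sum of roots of $U_+$, $v\in W_L$, $\delta\in\Z\Phi$ and $\lan\delta,\mu\ran=j$. Lemma \ref{lemma estimate} gives the inequality.

In the last case we have $\lan\beta,\mu\ran=0$, so $\beta=0$. As $q<p$, the stabilizer of $\lambda+\rho$ in $W\ltimes p\Z\Phi$ is trivial. Thus $w'=vw$, and $w'=w$.
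\end{proof}

\subsection{Prismatic $F$-crystals with $G$-structure}\label{subsection crystals}
Let $X$ be a proper smooth scheme over $\Zb$. Let $\Pc$ be a prismatic $F$-crystal with $G$-structure on its $p$-adic completion. This is a $G$-torsor on the absolute prismatic site, together with an isomorphism $\phi:\varphi^\ast\Pc[1/I]\simeq\Pc[1/I]$.

We recall its realizations, cf. \cite{Bh,GR,IKY}. The \'etale realization is a $G(\Z_p)$-local system on the generic fiber. The crystalline realization is an $F$-crystal $\Ic$ with $G$-structure on $X_k$. It gives a $G$-torsor with flat connection on $X$, also denoted by $\Ic$. For each prism $(B,I)$ over $X$ there is a natural isomorphism
\begin{equation}\label{eq dR}
(\varphi^\ast\Pc)(B)\otimes_BB/I\simeq\Ic\otimes_{\Ol_X}B/I.
\end{equation}
If $I=(p)$, it is the reduction of a Frobenius equivariant isomorphism between $(\varphi^\ast\Pc)(B)$ and the value of the crystal $\Ic$ on $B$.

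\begin{definition}\label{def versal}
We call $\Pc$ versal of type $\mu$ if $\Ic$ has a reduction to a $P$-torsor $\Ic_+$ with the following properties.
\begin{enumerate}
\item Call a trivialization of $(\varphi^\ast\Pc)(B)$ adapted if it reduces to a section of $\Ic_+$ under \eqref{eq dR}. Locally on every prism $B$ over $(\Sg,t)$, there are an adapted trivialization of $\varphi^\ast\Pc$ and a trivialization of $\Pc$ in which $\phi=\mu(t)$.
\item For a $P$-module $E$, let $\E(E)=\Ic_+\times^PE$. The Kodaira-Spencer map $\T_X\ra\E(\gf/\pf)$ is an isomorphism.
\end{enumerate}
\end{definition}

Until subsection \ref{subsection Shimura}, we fix such a pair $(X,\Pc)$. By (2), $X$ has relative dimension $n$. Let $\V=\E(V)$, with its connection and Hodge filtration, and let $\Wc_\nu=\E(W_\nu)$. Choose a model $V_0$ of $V$ over a finite unramified extension $O$ of $\Z_p$. We write $R\Gamma_\et(X_C,\Lb)$ for the cohomology of the local system attached to $V_0$, tensored over $O$ with $\Zb$.

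On prisms over $\Sg$ we have the vector bundle $\Pc(V)$, and $(\varphi^\ast\Pc)(V)=\varphi^\ast(\Pc(V'))$. Put
\[\Mf(V)=R\Gamma\big((X/\Sg)_\pris,\Pc(V)\big).\]
We use the following results of Guo-Reinecke, which extend those of \cite{BMS,BS} to coefficients. They are applied to $V_0$, viewed as a representation over $\Z_p$, and decomposed under the action of $O$.

\begin{theorem}[\cite{GR} sections 5, 6 and 8]\label{thm GR}
The complex $\Mf(V)$ is perfect over $\Sg$, and $\phi$ induces an isomorphism $\varphi^\ast\Mf(V')[1/t]\simeq\Mf(V)[1/t]$. There are natural isomorphisms
\[\varphi^\ast\Mf(V')/u\simeq R\Gamma_\dR(X,\V),\qquad\Mf(V)\otimes_\Sg\mathbb{W}(C^\flat)\simeq R\Gamma_\et(X_C,\Lb)\otimes_{\Zb}\mathbb{W}(C^\flat),\]
where $\Sg\ra\mathbb{W}(C^\flat)$ is the flat map sending $u$ to $[p^\flat]$.
\end{theorem}

\subsection{Differential forms on free $\delta$-rings}\label{subsection forms}
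Completions are $(p,t)$-adic. Let $S$ be the completion of a smooth $\Sg$-algebra, and let $B=S^\delta$ be the completed free $\delta$-$\Sg$-algebra on $S$. If $x$ is a system of \'etale coordinates on $S$, then $B$ is the completion of $S\otimes_{\Sg[x]}\Sg\{x\}$, by \cite{BS} Lemma 2.18. In particular $B$ is flat over $\Sg$.

For a finite projective $B$-module $M$, the ring $B\oplus M$ with $M^2=0$ is a $\delta$-ring with $\varphi(M)=0$. By the universal property of $B$, there is thus a unique $\Sg$-derivation $d:B\ra B\otimes_S\widehat\Omega^1_{S/\Sg}$ which extends that of $S$ and \emph{kills $\varphi(B)$}. It is integrable, since the commutator of two derivations killing $\varphi(B)$ also kills $\varphi(B)$. We obtain a complex
\[\Omega^\bullet_B:=B\otimes_S\widehat\Omega^\bullet_{S/\Sg},\]
functorial in $S$. It is a quotient of the usual de Rham complex of $B$. The next lemma reflects the fact that the Frobenius of the Witt scheme is a $\mathbb{G}_a^\sharp$-torsor \cite{Dri,Bh}.

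\begin{lemma}\label{lemma Poincare}
The Frobenius induces a quasi-isomorphism $B\otimes_{\Sg,\varphi}\Sg\ra\Omega^\bullet_B$.
\end{lemma}
\begin{proof}
By completeness and flatness we may work modulo $(p,u)$, where the map is the relative Frobenius over $k$. By \'etale base change and the K\"unneth formula, we are reduced to $k\{x\}=k[x_0,x_1,\dots]$ with $x_{i+1}=\delta(x_i)$. The complex is given by the derivation $\partial$ with $\partial x_0=1$ and $\partial x_{i+1}=-x_i^{p-1}\partial x_i$.

Over its subring of $p$-th powers, $k\{x\}$ has the basis $e_r=\prod x_i^{r_i}$ for $r\geq0$, where $r=\sum r_ip^i$ is the $p$-adic expansion. Give $x_i$ the degree $p^i$. Then $\partial$ has degree $-1$, so $\partial e_r$ is a combination of the $e_{r'}$ with $r'<r$. For $r>0$ the coefficient of $e_{r-1}$ is, up to sign, the lowest nonzero digit of $r$. Hence $\partial$ is surjective, and its kernel is spanned by $e_0$.
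\end{proof}

Choose a surjective \'etale map $Z\ra X$, with $Z$ affine, and a section of $\Ic_+$ over $Z$. Let $Z^{(r)}$ be the fiber product of $r+1$ copies of $Z$ over $X$. It is a smooth closed subscheme of $Z^{r+1}$, which is the fiber at $t=0$ of $Z^{r+1}\otimes_{\Zb}\Sg$. Let $S^r$ be the completed coordinate ring of the dilatation of $Z^{r+1}\otimes\Sg$ along this subscheme. Over an open subset of $X$ with \'etale coordinates $x$, it has the \'etale coordinates
\[x^{(0)},\qquad z^{(i)}=(x^{(i)}-x^{(0)})/t\quad(1\leq i\leq r).\]
Put $B^r=(S^r)^\delta$ and $\ov B^r=B^r/t$.

For a bounded prism $A$ over $\Sg$, a map of prisms $B^r\ra A$ is the same as an $(r+1)$-tuple in $Z(A)$ whose members have the same image in $X(A/t)$. Thus $B^0$ covers the final object of $(X/\Sg)_\pris$, and $B^\bullet$ is its \v{C}ech nerve. Consequently $\Mf(V)$ is computed by the cosimplicial module $\Pc(V)(B^\bullet)$.

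Let $\T^r$ be the dual of $\Omega^1_{B^r}$. Then $\T^0/t=\ov B^0\otimes\T_X$, and the coordinates above show that
\begin{equation}\label{eq tangent}
\T^r=\Big\{(D_i)\in\bigoplus_{i=0}^r\pr_i^\ast\T^0\ :\ \text{all }D_i\text{ have the same image in }\ov B^r\otimes\T_X\Big\}.
\end{equation}
Let $\Omega^\bullet_{\ov B^r/X}$ be the quotient of $\Omega^\bullet_{B^r}/t$ by the ideal generated by $\Omega^1_X$. Its differential is $\Ol_X$-linear.

\begin{lemma}\label{lemma relative}
For an $L$-module $E$ of finite length over $\Zb$, the total complex of $\E(E)\otimes\Omega^\bullet_{\ov B^\bullet/X}$ computes $R\Gamma(X,\E(E))$.
\end{lemma}
\begin{proof}
Let $R^r$ be the completed tensor product of $r+1$ copies of $\ov B^0$ over $\Ol_X$. An element $(D_i)$ of $\T^r$ with zero image in $\ov B^r\otimes\T_X$ has all $D_i$ divisible by $t$, so it kills the image of $R^r$ in $\ov B^r$. We get a map of complexes $R^r\ra\Omega^\bullet_{\ov B^r/X}$. By flat descent, and by d\'evissage on $E$, it suffices to show that this map is a quasi-isomorphism modulo $p$.

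We use the local coordinates. A point of $B^r$ with values in a $k$-algebra, on which $u$ acts by zero, consists of a point of $Z^{(r)}$, of Witt vectors $\underline x^{(0)}$ lifting its coordinates, and of arbitrary Witt vectors $\underline z^{(i)}$. Its image in $\Spec\,R^r$ is given by
\[\underline x^{(i)}=\underline x^{(0)}+p\,\underline z^{(i)}=\underline x^{(0)}+\mathsf{V}\mathsf{F}\underline z^{(i)},\]
where $\mathsf{V}$ and $\mathsf{F}$ are the Verschiebung and the Frobenius. So $\ov B^r/p$ is the free extension of a ring $A$ by the Witt components of the $\underline z^{(i)}$, and $R^r/p$ is the subalgebra generated over $A$ by their $p$-th powers. The differential is $A$-linear, and we conclude by the computation in Lemma \ref{lemma Poincare}.
\end{proof}

\section{Lattices in Breuil-Kisin cohomology}

In this section we fix an integer $m\geq1$. We first construct a family of lattices in a category which depends only on $(G,\mu)$. We then transfer it to the cohomology of $X$.

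\subsection{Equivariant complexes}\label{subsection complexes}
Let $\Lambda=\Zb[t]$. Let $\Gc$ be the dilatation of $G_\Lambda$ along the subgroup $P$ of its fiber at $t=0$, cf. \cite{MRR}. It is a smooth affine group scheme over $\Lambda$, and
\[\Gc(R)=\{g\in G(R):\ g\bmod t\in P(R/t)\}\]
if $R$ has no $t$-torsion. Its Lie algebra is $\kf=t\uf_-[t]\oplus\pf[t]$. Its fiber at $t=0$ is $P\ltimes U$, where $U$ is the vector group with Lie algebra $\uf=t\uf_-$, and $P$ acts on $U$ through $L$.

The coordinate ring of $\Gc$ is a subring of $\Ol(G)[t^{\pm1}]$, graded by the power of $t$. So we can speak of graded $\Gc$-modules, and we call this grading the \emph{$t$-degree}. Note that $\uf$ has $t$-degree $1$. If $V^b$ denotes the part of $V$ of weight $b$ under $\mu$, then
\[\wt V=\bigoplus_bt^{-b}V^b[t]\subset V[t^{\pm1}]\]
is a graded $\Gc$-module. Indeed it is stable under $P$ and under the dilatation of $U_-$, and their product is an open neighborhood of the fiber $t=0$ in $\Gc$. The module $\wt V/t$ is a copy of $V$, on which $P$ acts through $L$ and $U$ acts as $U_-$.

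\begin{definition}
An equivariant complex is a bounded complex $(N,d)$ of graded $\Gc$-modules, together with $\Gc$-equivariant maps preserving the $t$-degree
\[\pi:\gf[t]\otimes_\Lambda N^i\ra N^i,\qquad\iota:\kf\otimes_\Lambda N^i\ra N^{i-1},\]
such that $\pi$ is a Lie algebra action commuting with $d$ and with all $\iota_\xi$, and
\[\iota_\xi^2=0,\qquad d\iota_\xi+\iota_\xi d=\Lc_\xi-\pi(\xi)\qquad(\xi\in\kf).\]
Here $\Lc$ is the derivative of the action of $\Gc$.
\end{definition}

This is the notion of \cite{BL}. Equivariant complexes form a dg category with shifts and cones. Let $\Dc$ be the triangulated category obtained from its homotopy category by inverting the quasi-isomorphisms. We write $\Hom^\ast(N,N')=\bigoplus_i\Hom_\Dc(N,N'[i])$.

We need three kinds of objects.
\begin{itemize}
\item The module $V[t]/p^m$, with its natural actions and $\iota=0$.
\item For a $P$-module $E$ and an integer $d$, the object $\Verm(E,d)$. This is $\Verm(E)$ placed in $t$-degree $d$, with $t=0$, $\iota=0$, and $\Gc$ acting through $P$.
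\item For a graded $\Gc$-module $M$, the Chevalley-Eilenberg chain complex
\[\ind\,M=\Wedge^\bullet\kf\otimes U(\gf)\otimes M\]
for the action $\xi(y\otimes v)=-y\xi\otimes v+y\otimes\Lc_\xi v$ of $\kf$. Here $\Gc$ acts diagonally, $\pi$ is left multiplication on $U(\gf)$, and $\iota_\xi$ is exterior multiplication by $\xi$.
\end{itemize}
The functor $\ind$, extended to complexes, is left adjoint to the functor which forgets $\pi$ and $\iota$. Both functors preserve quasi-isomorphisms, so
\begin{equation}\label{eq adjunction}
\Hom^\ast(\ind\,M,N)=\Ext^\ast_\Gc(M,N),
\end{equation}
where the extensions are taken among graded $\Gc$-modules.

The part $N_{\geq d}$ of $t$-degree at least $d$ is a subobject of $N$, since $\Ol(\Gc)$ is generated over $\Lambda$ in degrees $\leq0$. The functor $N\mapsto N_{\geq d}$ is exact, so it acts on $\Dc$, with a natural map to the identity. It follows that
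\begin{equation}\label{eq degree}
\Hom^\ast(N,N')=0\quad\text{if }N=N_{\geq d}\text{ and }N'_{\geq d}=0.
\end{equation}

\begin{lemma}\label{lemma ind}
Let $M$ be a graded $\Gc$-module of finite length which is killed by $t$. Then $\ind\,M$ has a finite filtration in $\Dc$ whose graded pieces are the objects $\Verm(H_i(\uf,M)_d,d)[i]$, for $i,d\in\Z$.
\end{lemma}
\begin{proof}
The ideal $\uf$ of $\kf/t=\pf\ltimes\uf$ acts trivially on $U(\gf)$, and $U(\gf)$ is free over $U(\pf)$. By the Hochschild-Serre spectral sequence, $H^{-i}(\ind\,M)=\Verm(H_i(\uf,M))$. The canonical truncations $\tau_{\leq i}$ of an equivariant complex are subobjects, because $\iota$ lowers the cohomological degree. We filter first by these truncations and then by the $t$-degree. On the resulting pieces $U$ acts trivially, for reasons of $t$-degree.
\end{proof}

\subsection{Extensions between Verma modules}

\begin{proposition}\label{prop vanishing}
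Suppose that $\Hom^\ast(\Verm(\ov E_w,d),\Verm(\ov E_{w'},d'))\neq0$. Then
\[d'-d\geq\max\Big(0,\ \frac pq\big(a(w)-a(w')\big)\Big).\]
If moreover $d'-d=a(w)-a(w')$, then $w=w'$.
\end{proposition}
\begin{proof}
Put $N=\Verm(\ov E_{w'},d')$. We claim that there are an integer $j$ with $0\leq pj\leq d'-d$ and a module $Y$ of level $j$ such that
\[\Ext^\ast_{P_k}(\ov E_w\otimes Y,\Verm(\ov E_{w'}))\neq0.\]
Granting this, Proposition \ref{prop linkage} gives $a(w)-a(w')\leq qj$, and the inequality follows. If $d'-d=a(w)-a(w')$, then $pj\leq a(w)-a(w')\leq qj$. Hence $j=0$ and $a(w)=a(w')$, and so $w=w'$.

Suppose that the claim is false. We show by descending induction on $j\geq0$ that
\[\Hom^\ast(\Verm(\ov E_w\otimes Y,d+pj),N)=0\quad\text{for all }Y\text{ of level }j.\]
For $j=0$ and $Y=k$ this is a contradiction.

Put $E=\ov E_w\otimes Y$, $e=d+pj$ and $s=d'-e$. If $s<0$, we apply \eqref{eq degree}. Otherwise let $F$ be the space of polynomial functions of degree $\leq s$ on $U_k$. The group $U$ acts on it by translation and $P$ by conjugation. Consider the graded $\Gc$-module
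\[M=E\otimes F^\vee,\]
with $E$ placed in $t$-degree $e$.

We first check that $\Ext^\ast_\Gc(M,N)=0$. There is a change of rings spectral sequence
\[\Ext^b_{P_k\ltimes U_k}(M,\Ext^c_\Lambda(k,N))\Longrightarrow\Ext^{b+c}_\Gc(M,N),\]
in which $\Ext^c_\Lambda(k,N)$ is a sum of copies of $\Verm(\ov E_{w'})$ in the $t$-degrees $d'$ and $d'-1$. The group $U$ acts trivially on these and on $E$. As we consider graded extensions, only the part of $H^\ast(U_k,F)$ of total polynomial degree $s$ or $s-1$ contributes. In total degree $\leq s$, the Hochschild complex of $F$ is that of the injective module $\Ol(U_k)$, whose cohomology consists of the constants. So the initial terms are sums of copies of $\Ext^b_{P_k}(E,\Verm(\ov E_{w'}))$, and these vanish by assumption. By \eqref{eq adjunction}, we get $\Hom^\ast(\ind\,M,N)=0$.

Next we apply Lemma \ref{lemma ind}. We have $H_i(\uf,M)=E\otimes H^i(\uf,F)^\vee$. In total polynomial degree $l\leq s$, the cochain complex of $\uf$ with values in $F$ is the de Rham complex of $U_k$. For $l=0$ its cohomology is $k$. For $0<l\leq s$, the Cartier isomorphism shows that the cohomology vanishes unless $p\mid l$, and that its dual then has level $l/p$. Thus the graded pieces of $\ind\,M$ are the following: one copy of $\Verm(E,e)$, shifts of objects covered by the induction hypothesis, and objects of $t$-degree greater than $d'$. The functor $\Hom^\ast(-,N)$ kills $\ind\,M$ and the pieces of the last two kinds. Hence it kills $\Verm(E,e)$.
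\end{proof}

\subsection{The lattices}
Put
\[\Mb=\ind(t^{-n}\wt V/p^m),\qquad\Bb_{w,d}=\Verm(E_w/p^m,d)[n-\ell(w)].\]
Multiplication by $t$ is injective on $\Mb$, so we have subobjects $t^c\Mb\subset\Mb[1/t]$ for all $c\in\Z$.

In $\Wedge^\bullet\uf\otimes(t^{-n}\wt V/t)$, a vector of weight $b$ under $\mu$ has $t$-degree $-n-b$. The module $E_w$ has weight $a(w)-n$. By \eqref{eq Kostant} and Lemma \ref{lemma ind}, $\Mb/t\Mb$ is therefore an iterated extension of the objects $\Bb_{w,-a(w)}$, each taken once. The last assertion of Proposition \ref{prop vanishing} shows that there are no morphisms of any degree between two different ones. Hence
\begin{equation}\label{eq layers}
t^c\Mb/t^{c+1}\Mb\simeq\bigoplus_{w\in\JW}\Bb_{w,c-a(w)}.
\end{equation}

\begin{definition}
A function $g:\JW\ra\Z$ is admissible if for all $w,w'$ we have
\[g(w')-g(w)\leq\max\Big(0,\ \Big\lceil\frac pq\big(a(w)-a(w')\big)\Big\rceil\Big).\]
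\end{definition}

The functions $0$ and $-a$ are admissible. The set of admissible functions is stable under adding constants, and under the pointwise maximum $g\vee h$ and minimum $g\wedge h$.

\begin{proposition}\label{prop lattices}
There are objects $\Mb_g\in\Dc$ for admissible $g$, and compatible maps $\Mb_g\ra\Mb_h$ for $h\leq g$, with the following properties.
\begin{enumerate}
\item The cone of $\Mb_g\ra\Mb_h$ has a finite filtration, indexed by $c\in\Z$. Its $c$-th graded piece is the direct sum of the $\Bb_{w,c-a(w)}$ with $h(w)\leq c-a(w)<g(w)$.
\item Multiplication by $t$ identifies $\Mb_g$, with its $t$-degree shifted by one, with $\Mb_{g+1}$.
\item We have $\Mb_{-a}\simeq\Mb$ and $\Mb_0\simeq V[t]/p^m$.
\item For any admissible $g$ and $h$, the square formed by $\Mb_{g\vee h}\ra\Mb_g$ and $\Mb_h\ra\Mb_{g\wedge h}$ extends to a morphism of triangles which is an isomorphism on the cones of these two maps.
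\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Bc_g\subset\Dc$ be the triangulated subcategory generated by the $\Bb_{w,d}$ with $d<g(w)$, and let $\Ac_g$ be its left orthogonal. If $d\geq g(w)$ and $d'<g(w')$, then $d'-d<g(w')-g(w)$. So $\Bb_{w,d}\in\Ac_g$ for $d\geq g(w)$, by Proposition \ref{prop vanishing} and admissibility. By \eqref{eq degree}, we also have $t^c\Mb\in\Ac_g$ for large $c$.

We use the formalism of semiorthogonal decompositions, cf. \cite{BK} section 1. The objects $N$ which fit in a triangle
\[N_g\lra N\lra N^g,\qquad N_g\in\Ac_g,\quad N^g\in\Bc_g,\]
form a triangulated subcategory, on which $N\mapsto N_g$ and $N\mapsto N^g$ are exact functors. For every admissible $g$, this subcategory contains all $\Bb_{w,d}$, and by \eqref{eq layers} all $t^c\Mb$. The triangulated category generated by these objects is stable under the two functors.

We define $\Mb_g=N_g$ for $N=t^{-c}\Mb$ with $c$ large. By \eqref{eq layers}, this does not depend on $c$, and (2) is clear. If $h\leq g$, then $\Bc_h\subset\Bc_g$, so that $\Mb_g=(\Mb_h)_g$. This defines the transition maps, and the cone of $\Mb_g\ra\Mb_h$ is $(N_h)^g$. The exact functor $((-)_h)^g$ kills $t^c\Mb$ for large $c$. It fixes $\Bb_{w,d}$ if $h(w)\leq d<g(w)$, and kills it otherwise. Applying it to the $t$-adic filtration of $N$ gives (1).

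By \eqref{eq layers}, we have $\Mb\in\Ac_{-a}$ and $N/\Mb\in\Bc_{-a}$, so $\Mb_{-a}=\Mb$. Similarly $N_{\geq0}\in\Ac_0$ by \eqref{eq degree}, and $N/N_{\geq0}\in\Bc_0$ by \eqref{eq layers}. Thus
\[\Mb_0=\Mb[1/t]_{\geq0}=\big(\Wedge^\bullet\gf\otimes U(\gf)\otimes V/p^m\big)[t].\]
This is the standard resolution of $V[t]/p^m$, which proves (3).

Finally, (1) shows that the cone of $\Mb_{g\vee h}\ra\Mb_g$ lies in $\Bc_h$, so that $(\Mb_g)_h=\Mb_{g\vee h}$. The morphism of triangles in (4) is the one induced by $\Mb_g\ra\Mb_{g\wedge h}$ on the triangles attached to $h$. By (1) again, the cone of this map lies in $\Ac_h$. Hence $(\Mb_g)^h\ra(\Mb_{g\wedge h})^h$ is an isomorphism.
\end{proof}

\subsection{The realization functor}
We now construct a functor from $\Dc$ to the derived category of $\Sg$-modules. It forgets the $t$-degree.

Let $B=B^r$ be as in subsection \ref{subsection forms}. Lift the chosen section of $\Ic_+$ to an adapted trivialization of $\varphi^\ast\Pc$ over $B^0$, and pull it back to $B$ by $\pr_0$. Two adapted trivializations differ by an element of $\Gc(B)$. So they define a trivial $\Gc$-torsor $Q=Q^r$ over $\Spec\,B$, with a map to $\varphi^\ast\Pc$, and this is compatible with the cosimplicial structure. For a $\Gc$-module $M$, let $Q(M)$ be the associated $B$-module. By Definition \ref{def versal} (1), $\phi$ gives an isomorphism
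\begin{equation}\label{eq modification}
Q(\wt V)\simeq\Pc(V)(B).
\end{equation}

Since $d$ kills $\varphi(B)$, every Frobenius pullback $M\otimes_{B,\varphi}B$ has the flat connection $1\otimes d$ with values in $\Omega^1_B$. In particular $\varphi^\ast\Pc$ has such a connection. Its failure to preserve $\Ic_+$ modulo $t$ is measured by a linear map
\[\theta:\T^r\lra\ov B^r\otimes\E(\gf/\pf).\]

\begin{lemma}\label{lemma KS}
The map $\theta$ is surjective, with kernel $\bigoplus_{i=0}^rt\cdot\pr_i^\ast\T^0$.
\end{lemma}
\begin{proof}
The torsor and its connection are pulled back by $\pr_0$. By \eqref{eq tangent}, it suffices to show that $\theta$ is an isomorphism on $\T^0/t$. This is a map between projective $\ov B^0$-modules of rank $n$, and $\ov B^0/p$ is locally a polynomial ring over $Z_k$. So we can check it at $k$-points.

A $k$-point of $\ov B^0$ is a map of prisms $B^0\ra\Zb$ with $u\mapsto0$. Let $v$ be a tangent vector at its image in $X(k)$. By the universal property of $B^0$, the map extends to a map of prisms $B^0\ra\Zb[\epsilon]$ which induces $v$, where $\epsilon^2=0$ and $\varphi(\epsilon)=0$. We now have two isomorphisms
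\[(\varphi^\ast\Pc)(\Zb[\epsilon])\simeq(\varphi^\ast\Pc)(\Zb)\otimes\Zb[\epsilon]\]
lifting the identity. The first comes from the fact that $\varphi$ factors through $\Zb$, and it computes $\theta(v)$. The second comes from the crystal $\Ic$, with the trivial divided powers on $(\epsilon)$, and it computes the Kodaira-Spencer class of $v$. Both commute with Frobenius. They therefore differ by an automorphism $1+\epsilon\gamma$ which commutes with Frobenius. As $\varphi^\ast(1+\epsilon\gamma)=1$ and Frobenius is invertible after inverting $p$, we get $\gamma=0$. We conclude by Definition \ref{def versal} (2).
\end{proof}

Let $\Omega^\bullet_Q$ be the quotient of the de Rham algebra of $Q$ over $\Sg$ by the relations which define $\Omega^\bullet_B$. A trivialization of $Q$ identifies it with $\Omega^\bullet_B\otimes_\Lambda\Omega^\bullet_{\Gc/\Lambda}$. Let $\omega\in\Omega^1_Q\otimes\gf$ be the pullback of the connection form of $\varphi^\ast\Pc$. It is $\Gc$-invariant and satisfies the Maurer-Cartan equation. Its contraction with the vector field defined by $\xi\in\kf$ is $\xi$.

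For an equivariant complex $N$, we give $\Omega^\bullet_Q\otimes_\Lambda N$ the diagonal action of $\Gc$, and the operators
\[\mathbf{d}=d+d_N+\pi(\omega),\qquad\mathbf{i}_\xi=(\text{contraction with }\xi)+\iota_\xi,\]
with the usual signs. Then $\mathbf{d}^2=0$, and $\mathbf{d}\mathbf{i}_\xi+\mathbf{i}_\xi\mathbf{d}$ is the derivative of the diagonal action. So the invariant elements which are killed by all $\mathbf{i}_\xi$ form a subcomplex $\Gamma^r(N)$. These complexes are cosimplicial in $r$, and we let $\Gamma(N)$ be the total complex.

Restriction to a section $s$ of $Q$ gives an isomorphism
\begin{equation}\label{eq local}
\Gamma^r(N)\simeq\big(\Omega^\bullet_B\otimes_\Lambda N,\ d+d_N+\pi(s^\ast\omega)\big).
\end{equation}
Indeed, the invariants are identified with $\Omega^\bullet_B\otimes\Wedge^\bullet\kf^\vee\otimes N$, and each element of $\Omega^\bullet_B\otimes N$ is the constant term of exactly one invariant killed by all $\mathbf{i}_\xi$. As $B$ is flat over $\Lambda$, the functor $\Gamma$ preserves quasi-isomorphisms. It thus defines an exact functor on $\Dc$.

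\begin{proposition}\label{prop realization}
There are isomorphisms
\begin{enumerate}
\item $\Gamma(V[t]/p^m)\simeq\varphi^\ast\Mf(V')/p^m$,
\item $\Gamma(\Bb_{w,d})\simeq R\Gamma(X_m,\Wc^\vee_{w\cdot\lambda})[-\ell(w)]$,
\item $\Gamma(\Mb)\simeq\Mf(V)/p^m$.
\end{enumerate}
Under (1) and (3), the augmentation $\Mb[1/t]\ra V[t^{\pm1}]/p^m$ induces $\pm\phi^{-1}$.
\end{proposition}
\begin{proof}
(1) Since $\iota=0$, the complex $\Gamma^r(V[t])$ is $\Pc(V')(B)\otimes_{B,\varphi}\Omega^\bullet_B$. Now apply Lemma \ref{lemma Poincare}.

(2) Let $E=E_w/p^m$, and use \eqref{eq local} for $N=\Verm(E,d)$ with the section fixed above. This section comes from $B^0$, so modulo $t$ the coefficients of $s^\ast\omega$ lie in $\ov B\otimes\Omega^1_X$. Write the image of $s^\ast\omega$ in $\gf/\pf$ as $\sum_{i=1}^n\theta_i\otimes e_i$, for a basis $(e_i)$ of $\uf_-$. By Lemma \ref{lemma KS}, the $\theta_i$ form a basis of $\ov B\otimes\Omega^1_X$, which is a direct summand of $\Omega^1_B/t$.

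Filter the complex by the Poincar\'e-Birkhoff-Witt degree minus the degree of forms. This increasing filtration is exhaustive and bounded below. The graded complex is the Koszul complex $\Omega^\bullet_B/t\otimes\Sym(\uf_-)\otimes E$, with differential $\sum\theta_i\otimes e_i$. Hence the inclusion of the subcomplex
\[(\theta_1\wedge\dots\wedge\theta_n\wedge\Omega^\bullet_B/t)\otimes E\]
is a quasi-isomorphism. The operator $\pi(s^\ast\omega)$ vanishes on this subcomplex. By the naturality of \eqref{eq dR}, the subcomplex is therefore $\E(E)\otimes\Omega^n_X\otimes\Omega^\bullet_{\ov B/X}[-n]$, compatibly with the cosimplicial maps. We have $\E(E_w)\otimes\Omega^n_X\simeq\Wc^\vee_{w\cdot\lambda}$, and Lemma \ref{lemma relative} gives (2).

(3) Let $M=t^{-n}\wt V/p^m$. Complete $e_1,\dots,e_n$ by a basis $e_{n+1},\dots,e_f$ of $\pf$. Put $\xi_i=te_i$ for $i\leq n$ and $\xi_i=e_i$ for $i>n$, so that $(\xi_i)$ is a basis of $\kf$. Write $\omega=\sum\omega_i\otimes e_i$. We proceed in three steps.

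First, under the operators $\mathbf{i}_\xi$, the module $\Omega^\bullet_Q\otimes\ind\,M$ is free over $\Wedge^\bullet\kf$ on its subcomplex $\Omega^\bullet_Q\otimes U(\gf)\otimes M$. The group $\Gc$ acts trivially on $\Wedge^f\kf$, because $G$ is reductive. Hence $\mathbf{i}_{\xi_1}\cdots\mathbf{i}_{\xi_f}$ defines a bijection
\[\big(\Omega^\bullet_Q\otimes U(\gf)\otimes M\big)^\Gc[f]\lra\Gamma^r(\ind\,M).\]
It is a map of complexes. Indeed, on invariants, its commutator with $\mathbf{d}$ is the action of the Chevalley-Eilenberg boundary of $\xi_1\wedge\dots\wedge\xi_f$, and this boundary is zero since $\kf$ is unimodular.

Second, view $\omega$ as a map from the dual of $\Omega^1_Q$ to $\Ol(Q)\otimes\gf$. On the vectors tangent to the fibers of $Q$, it is the injection induced by $\kf\subset\gf[t]$. On the quotient by these vectors, it induces $\theta$. By Lemma \ref{lemma KS}, the $\omega_i$ thus form a basis of a direct summand of $\Omega^1_Q$, with quotient $\Ol(Q)\otimes_B\Kc^r$, where
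\[\Kc^r=(\ker\theta)^\vee=\bigoplus_{i=0}^rt^{-1}\pr_i^\ast\Omega^1_{B^0}.\]
The form $\omega_1\wedge\dots\wedge\omega_f$ is closed and invariant. We filter as in (2). The graded complex is the Koszul complex for $\sum\omega_i\otimes e_i$, which is $\Ol(Q)$-linear, and taking invariants is exact on equivariant $\Ol(Q)$-modules. So the inclusion of the subcomplex
\[\big(\omega_1\wedge\dots\wedge\omega_f\wedge\Omega^\bullet_Q\otimes1\otimes M\big)^\Gc[f]\simeq\Wedge^\bullet\Kc^r\otimes Q(M)\]
is a quasi-isomorphism. Both steps are compatible with the cosimplicial maps.

Third, as in \cite{BdJ}, the identity of the cosimplicial $B^\bullet$-module $\Kc^\bullet$ is homotopic to zero. The homotopy attaches to $\alpha:[r]\ra[1]$ the projection onto the summands with $\alpha(i)=1$. So $\Wedge^j\Kc^\bullet\otimes Q^\bullet(M)$ is acyclic for $j>0$, and $\Gamma(\ind\,M)$ is computed by $Q^\bullet(M)$. Multiplication by $t^n$, followed by \eqref{eq modification}, identifies the latter with $\Pc(V)(B^\bullet)/p^m$. This proves (3).

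For the last assertion, invert $t$, so that $\Kc^r=\Omega^1_B[1/t]$. The contraction of $\omega_1\wedge\dots\wedge\omega_f$ with $\xi_1,\dots,\xi_f$ is $\pm t^n$. Hence the composite map
\[\Wedge^\bullet\Kc^r\otimes Q(M)\lra\Gamma^r(\ind\,M)\lra\Omega^\bullet_B\otimes Q(V[t^{\pm1}]/p^m)\]
is multiplication by $\pm t^n$. It remains to recall that \eqref{eq modification} is given by $\phi$.
\end{proof}

\subsection{Concavity and the absence of torsion}
The following lemma is a form of Jensen's inequality for the $L$-concave functions of \cite{Mur}.

\begin{lemma}\label{lemma concave}
Let $\tau$ be an integer valued function on the set of admissible functions, such that
\[\tau(g+1)=\tau(g),\qquad\tau(g)+\tau(h)\leq\tau(g\vee h)+\tau(g\wedge h).\]
If $g,g_1,\dots,g_N$ are admissible and $\sum g_j=Ng$, then $\sum\tau(g_j)\leq N\tau(g)$.
\end{lemma}
\begin{proof}
Consider the admissible $N$-tuples with sum $Ng$ for which $\sum\tau(g_j)$ is at least the given value. Choose one which minimizes
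\[\sum_j\sum_{w,w'}(g_j(w)-g_j(w'))^2.\]
Suppose that some difference, say $g_1-g_2$, takes values both above and below an integer $c$. Replace $g_1$ and $g_2$ by $(g_1-c)\vee g_2$ and $((g_1-c)\wedge g_2)+c$. This preserves their sum and does not decrease $\sum\tau(g_j)$. Up to constants, it replaces their difference $h=g_1-c-g_2$ by $|h|$. Since $h$ takes both signs, the sum of squares decreases strictly, which is a contradiction.

So for all $w,w'$, the integers $g_j(w)-g_j(w')$ differ from each other by at most $1$. Their mean is the integer $g(w)-g(w')$, and hence they are all equal to it. Thus each $g_j-g$ is constant, and $\sum\tau(g_j)=N\tau(g)$.
\end{proof}

\begin{theorem}\label{thm torsion}
Assume that $q\leq p-2$. Then $H=H^i(\Mf(V)/p^m)$ has no $u$-torsion, for all $i$ and $m$. Let $H'=\phi(\varphi^\ast H^i(\Mf(V')/p^m))\subset H[1/t]$ and $N^r=H'\cap t^rH$. Then
\[N^r/(N^{r+1}+tN^{r-1})\simeq\bigoplus_{a(w)=r}H^{i-\ell(w)}(X_m,\Wc^\vee_{w\cdot\lambda}).\]
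\end{theorem}
\begin{proof}
For admissible $g$, put $\Mf_g=\Gamma(\Mb_g)$ and $H^i_g=H^i(\Mf_g)$. We use Propositions \ref{prop lattices} and \ref{prop realization}. Since $X$ is proper, the transition maps $H^i_g\ra H^i_h$ have kernel and cokernel of finite length. As $H^i_{-a}=H$, each $H^i_g$ is finitely generated over $\Sg$ and killed by a power of $p$. So its $u$-power torsion, which is also its $t$-power torsion, has finite length. We denote this length by $\tau(g)$. Clearly $\tau(g+1)=\tau(g)$.

Proposition \ref{prop lattices} (4) gives a Mayer-Vietoris sequence
\begin{equation}\label{eq MV}
\cdots\lra H^i_{g\vee h}\lra H^i_g\oplus H^i_h\lra H^i_{g\wedge h}\lra H^{i+1}_{g\vee h}\lra\cdots.
\end{equation}
The kernel of the map from $H^i_{g\vee h}$ has finite length. Therefore the sequence of torsion submodules is still exact at $H^i_g\oplus H^i_h$, and $\tau$ satisfies the hypotheses of Lemma \ref{lemma concave}.

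The $q$ functions
\[g_j=\Big\lfloor\frac{j-pa}{q}\Big\rfloor\qquad(0\leq j<q)\]
are admissible, and their sum is $-pa$. We apply the lemma to these functions together with $p-q$ copies of $0$. Since $\tau(g_j)\geq0$, we obtain
\[(p-q)\,\tau(0)\leq p\,\tau(-a).\]
Write $\tau_V=\tau(-a)$ for the length of the torsion of $H^i(\Mf(V)/p^m)$. The map $\varphi:\Sg\ra\Sg$ is finite free of rank $p$, and $H^i_0=\varphi^\ast H^i(\Mf(V')/p^m)$. So $\tau(0)=p\tau_{V'}$, and
\begin{equation}\label{eq key}
(p-q)\,\tau_{V'}\leq\tau_V.
\end{equation}
This holds for every member of the finite orbit of $V$ under $V\mapsto V'$. As $p-q\geq2$, it forces $\tau_V=0$.

Next we show that $\tau(g)=0$ for every admissible $g$. The value $g(w)$ depends only on $a(w)$. So, up to a constant, $g+a$ is a sum $\chi_1+\dots+\chi_N$, where each $\pm\chi_j$ is the indicator function of a set $\{w:a(w)\leq c\}$. The functions $-a-\chi_j$ are admissible, because $p/q>1$. Lemma \ref{lemma concave}, applied to them and to $g$, gives $\tau(g)\leq(N+1)\tau(-a)=0$.

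Thus all $H^i_g$ are submodules of $H[1/t]$, with $H^i_0=H'$ and $H^i_{g+1}=tH^i_g$. The sequence \eqref{eq MV} breaks into short exact sequences, so $\vee$ and $\wedge$ correspond to intersection and sum. For $g=0\vee(r-a)$ we get $N^r=H^i_g$. Likewise $N^{r+1}+tN^{r-1}=H^i_h$, where
\[h=\big(0\vee(r+1-a)\big)\wedge\big(1\vee(r-a)\big).\]
Here $h-g$ is the indicator function of $\{w:a(w)=r\}$. By Proposition \ref{prop lattices} (1), the cone of $\Mb_h\ra\Mb_g$ is $\bigoplus_{a(w)=r}\Bb_{w,0}$. We conclude by Proposition \ref{prop realization} (2).
\end{proof}

\section{Applications to Shimura varieties}

\subsection{The integral comparison theorem}
We keep a pair $(X,\Pc)$ as in Definition \ref{def versal}. The following lemma is well known, cf. \cite{Min}.

\begin{lemma}\label{lemma structure}
Let $H$ be a finitely generated $\Sg$-module such that $H/p^mH$ has no $u$-torsion for all $m$. Then $H$ is a direct sum of modules of the form $\Sg$ and $\Sg/p^j$.
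\end{lemma}
\begin{proof}
Each $p^jH/p^{j+1}H$ is free over $k[[u]]$. So the kernels $K_j$ of the surjections $p^j:H/pH\ra p^jH/p^{j+1}H$ form an increasing chain of direct summands. Choose a basis of $H/pH$ adapted to this chain. A vector of $K_j$ has a lift killed by $p^j$: if $p^je=p^{j+1}e'$, replace $e$ by $e-pe'$. Lifting the basis in this way, with $j$ minimal for each vector, gives a map to $H$ from a direct sum as in the statement. It is bijective on the $p$-adic graded pieces, hence bijective.
\end{proof}

\begin{theorem}\label{thm comparison}
Let $X$ be proper and smooth over $\Zb$, with a prismatic $F$-crystal with $G$-structure which is versal of type $\mu$. Assume that $\lan\lambda+\rho,\alpha^\vee\ran\leq p-2$ for all $\alpha\in\Phi$, and put
\[A^i=\bigoplus_{w\in\JW}H^{i-\ell(w)}(X,\Wc^\vee_{w\cdot\lambda}).\]
\begin{enumerate}
\item We have $H^i(\Mf(V))\simeq A^i\otimes_{\Zb}\Sg$.
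\item We have $H^i_\et(X_C,\Lb)\simeq H^i_\dR(X,\V)\simeq A^i$, and similarly with coefficients modulo $p^m$.
\item The Hodge-de Rham spectral sequence of $\V$ degenerates at $E_1$ on $X$ and on every $X_m$. The Hodge filtration of $H^i_\dR(X,\V)$ consists of direct summands, and its $r$-th graded piece is the part of $A^i$ with $a(w)=r$.
\end{enumerate}
\end{theorem}
\begin{proof}
We use repeatedly that a perfect complex $K$ over $\Zb$ satisfies
\begin{equation}\label{eq UCT}
H^i(K/p^m)\simeq H^i(K)/p^m\oplus H^{i+1}(K)[p^m].
\end{equation}
By descending induction on $i$, the groups $H^i(K/p^m)$ for all $i$ and $m$ conversely determine the $H^i(K)$.

(1) The module $H^i(\Mf(V))/p^m$ embeds in $H^i(\Mf(V)/p^m)$. By Theorem \ref{thm torsion} with $q=p-2$ and Lemma \ref{lemma structure}, we have $H^i(\Mf(V))\simeq A_1^i\otimes\Sg$ for finitely generated $\Zb$-modules $A^i_1$. In particular $t$ is injective on all cohomology groups, and $A^i_1\simeq H^i(\Mf(V)/t)$. By \eqref{eq layers} and Proposition \ref{prop realization},
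\begin{equation}\label{eq HT}
\Mf(V)/(p^m,t)\simeq\bigoplus_{w\in\JW}R\Gamma(X_m,\Wc^\vee_{w\cdot\lambda})[-\ell(w)]
\end{equation}
for all $m$. Hence $A_1^i\simeq A^i$.

(2) The ring $\mathbb{W}(C^\flat)$ is a discrete valuation ring with uniformizer $p$. So (1) and Theorem \ref{thm GR} show that $H^i_\et(X_C,\Lb)$ has the same rank and elementary divisors as $A^i$.

By (1) for $V'$, the module $H^i(\varphi^\ast\Mf(V'))$ is also of the form $A_2^i\otimes\Sg$. It becomes isomorphic to $A^i\otimes\Sg$ after inverting $t$, and hence over $\Sg_{(p)}$. Thus $A^i_2\simeq A^i$. Since $u$ is injective on these modules, Theorem \ref{thm GR} gives $H^i_\dR(X,\V)\simeq A^i_2$. The statements modulo $p^m$ follow from \eqref{eq UCT}.

(3) The Kodaira-Spencer isomorphism identifies the Hodge graded de Rham complex of $\V$ with the image under $\E$ of the cochain complex $\Wedge^\bullet\uf_-^\vee\otimes V$, graded by the weights of $\mu$. The weights $w\cdot\lambda$ are pairwise not linked for $L$, as in the proof of Proposition \ref{prop linkage}. So this complex of $L$-modules is quasi-isomorphic to the sum of its cohomology groups \eqref{eq Kostant}; see also \cite{LP} Theorem 5.2. On $X_m$, the $E_1$-term of total degree $i$ is therefore $\bigoplus_wH^{i-\ell(w)}(X_m,\Wc^\vee_{w\cdot\lambda})$. By (2) it has the same length as $H^i_\dR(X_m,\V)$, and the spectral sequence degenerates.

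Let $K=R\Gamma_\dR(X,\V)$, and let $K^r$ be the hypercohomology of the $r$-th step of the Hodge filtration. We have shown that $H^i(K^r/p^m)\ra H^i(K/p^m)$ is injective. Hence so is $H^i(K^r)/p^m\ra H^i(K)/p^m$, for all $m$. Thus $H^i(K^r)$ is a pure submodule of the finitely generated module $H^i(K)$, and therefore a direct summand. This gives the remaining assertions.
\end{proof}

\subsection{Shimura varieties of abelian type}\label{subsection Shimura}
Let $(\mathbf G,\mathfrak X)$ be a Shimura datum of abelian type, and let $K=K_pK^p$ with $K_p$ hyperspecial and $K^p$ sufficiently small. Let $X$ be the base change to $\Zb$ of the integral canonical model of \cite{Kis}, at a place above $p$. Let $G$ be the reductive model, determined by $K_p$, of the quotient $\mathbf G^c$ of $\mathbf G$ on which the coefficient systems are defined. In the Hodge type case $\mathbf G^c=\mathbf G$. We normalize $\mu$ so that the Hodge filtration has type $P$.

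We use the main results of Imai-Kato-Youcis \cite{IKY}; see also Madapusi-Youcis \cite{MY}. They construct a prismatic $F$-crystal $\Pc$ with $G$-structure on $X$, whose \'etale realization is the standard $G(\Z_p)$-local system. It underlies a prismatic $F$-gauge of the type given by the Hodge cocharacter, and its filtered crystalline realization is the standard principal bundle with its Hodge filtration. This gives condition (1) of Definition \ref{def versal}. Moreover, the induced map from the completion of $X$ to the stack of such $F$-gauges is formally \'etale. By the Grothendieck-Messing theory of \cite{GM}, this gives condition (2). Thus $\Lb$, $\V$ and $\Wc_\nu$ are the usual automorphic sheaves.

\begin{theorem}\label{thm Shimura}
Assume that $X$ is proper and that $\lan\lambda+\rho,\alpha^\vee\ran\leq p-2$ for all $\alpha\in\Phi$. Then the conclusions of Theorems \ref{thm torsion} and \ref{thm comparison} hold for $X$. Moreover, for each $i$, the spaces $H^i_\et(X_C,\Lb/p)$ and $H^i_\dR(X_k,\V)$ have isomorphic semisimplifications as modules over $k[K^p\backslash\mathbf G(\mathbb A_f^p)/K^p]$.
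\end{theorem}
\begin{proof}
Only the last assertion remains to be proved. The Hecke correspondences away from $p$ are finite \'etale, and $\Pc$ is compatible with them \cite{IKY}. So they act on $\Mf(V)$ and $\Mf(V')$, and the isomorphisms of Theorem \ref{thm GR} are equivariant.

Let $H'=H^i(\varphi^\ast\Mf(V')/p)$. By Theorem \ref{thm torsion}, this is a free $k[[u]]$-module, as is its analogue in degree $i+1$. Theorem \ref{thm GR} gives
\[H'/uH'\simeq H^i_\dR(X_k,\V),\qquad H'\otimes_{k[[u]]}C^\flat\simeq H^i_\et(X_C,\Lb/p)\otimes_kC^\flat.\]
By the second isomorphism, the characteristic polynomial of any element of the Hecke algebra on $H'$ is its characteristic polynomial on \'etale cohomology. In particular it has coefficients in $k$. By the first isomorphism, it is then also the characteristic polynomial on de Rham cohomology. We conclude by the Brauer-Nesbitt theorem.
\end{proof}

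\begin{remark}\label{rmk limits}
\begin{enumerate}
\item Abelian varieties are not used in sections 2 and 3. Theorem \ref{thm comparison} therefore also applies to the integral canonical models of \cite{MY} which are proper schemes, with the coefficients defined by their $F$-gauges. For large $p$ these include Shimura varieties of exceptional type.
\item If $q(\lambda)=p-1$, the lattices $\Mf_g$ still exist, and \eqref{eq key} and \eqref{eq HT} still hold. But \eqref{eq key} no longer excludes torsion. We do not know whether Theorem \ref{thm comparison} holds in this case. For $q(\lambda)=p$ our construction does not apply.
\item For non-proper $X$ one would need logarithmic versions of Theorem \ref{thm GR} and of subsection \ref{subsection forms} on toroidal compactifications. We have not carried this out.
\end{enumerate}
\end{remark}

\begin{thebibliography}{99}

\bibitem{BL} Joseph Bernstein, Valery Lunts, \emph{Localization for derived categories of $(\mathfrak g,K)$-modules}, J. Amer. Math. Soc. 8 (1995), 819--856.

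\bibitem{Bh} Bhargav Bhatt, \emph{Prismatic $F$-gauges}, lecture notes, Princeton, 2022.

\bibitem{BdJ} Bhargav Bhatt, Aise Johan de Jong, \emph{Crystalline cohomology and de Rham cohomology}, arXiv:1110.5001.

\bibitem{BMS} Bhargav Bhatt, Matthew Morrow, Peter Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018), 219--397.

\bibitem{BS} Bhargav Bhatt, Peter Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. 196 (2022), 1135--1275.

\bibitem{BK} Alexei Bondal, Mikhail Kapranov, \emph{Representable functors, Serre functors, and mutations}, Math. USSR Izv. 35 (1990), 519--541.

\bibitem{Dri} Vladimir Drinfeld, \emph{Prismatization}, Selecta Math. 30 (2024), article 49.

\bibitem{Fal83} Gerd Faltings, \emph{On the cohomology of locally symmetric Hermitian spaces}, Lecture Notes in Math. 1029, Springer, 1983, 55--98.

\bibitem{Fal89} Gerd Faltings, \emph{Crystalline cohomology and $p$-adic Galois-representations}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989, 25--80.

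\bibitem{GM} Zachary Gardner, Keerthi Madapusi, \emph{An algebraicity conjecture of Drinfeld and the moduli of $p$-divisible groups}, arXiv:2412.10226.

\bibitem{GR} Haoyang Guo, Emanuel Reinecke, \emph{A prismatic approach to crystalline local systems}, Invent. Math. 236 (2024), 17--164.

\bibitem{IKY} Naoki Imai, Hiroki Kato, Alex Youcis, \emph{The prismatic realization functor for Shimura varieties of abelian type}, arXiv:2310.08472.

\bibitem{Jan} Jens Carsten Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem{Kis} Mark Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010), 967--1012.

\bibitem{LP} Kai-Wen Lan, Patrick Polo, \emph{Dual BGG complexes for automorphic bundles}, Math. Res. Lett. 25 (2018), 85--141.

\bibitem{LS1} Kai-Wen Lan, Junecue Suh, \emph{Vanishing theorems for torsion automorphic sheaves on compact PEL-type Shimura varieties}, Duke Math. J. 161 (2012), 1113--1170.

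\bibitem{LS2} Kai-Wen Lan, Junecue Suh, \emph{Vanishing theorems for torsion automorphic sheaves on general PEL-type Shimura varieties}, Adv. Math. 242 (2013), 228--286.

\bibitem{LL} Shizhang Li, Tong Liu, \emph{On the $u^\infty$-torsion submodule of prismatic cohomology}, arXiv:2204.13422.

\bibitem{MY} Keerthi Madapusi, Alex Youcis, \emph{On canonicity for integral models of Shimura varieties with hyperspecial level}, arXiv:2604.06442.

\bibitem{MRR} Arnaud Mayeux, Timo Richarz, Matthieu Romagny, \emph{N\'eron blowups and low-degree cohomological applications}, Algebr. Geom. 10 (2023), 729--753.

\bibitem{Min} Yu Min, \emph{Integral $p$-adic Hodge theory of formal schemes in low ramification}, Algebra Number Theory 15 (2021), 1043--1076.

\bibitem{MT} Abdellah Mokrane, Jacques Tilouine, \emph{Cohomology of Siegel varieties with $p$-adic integral coefficients and applications}, Ast\'erisque 280 (2002), 1--95.

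\bibitem{Mur} Kazuo Murota, \emph{Discrete convex analysis}, SIAM, 2003.

\bibitem{Ort1} Martin Ortiz, \emph{Theta operators on Hodge type Shimura varieties}, arXiv:2601.11260.

\bibitem{Ort2} Martin Ortiz, \emph{A de Rham weight part of Serre's conjecture and generalized mod $p$ BGG decompositions}, arXiv:2601.11271.

\bibitem{Pet} Alexander Petrov, \emph{Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator}, arXiv:2302.11389.

\bibitem{PT} Patrick Polo, Jacques Tilouine, \emph{Bernstein-Gelfand-Gelfand complexes and cohomology of nilpotent groups over $\Z_{(p)}$ for representations with $p$-small weights}, Ast\'erisque 280 (2002), 97--135.

\bibitem{Shen} Xu Shen, \emph{De Rham $F$-gauges and Shimura varieties}, arXiv:2403.01899.

\end{thebibliography}
\end{document}
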